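# Powers of the q-connection on equivariant Floer cohomology, and the p-curvature conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seidel's $q$-connection reduces to the quantum cap product when equivariance is forgotten. We show that this is the case $N=1$ of an identity valid over $\mathbb Z$ for every $N$: on $\mathbb Z/N$-equivariant Floer cohomology, the $N$-th power of the connection is the equivariant $N$-fold cap product. This proves the Etingof–Lee $p$-curvature conjecture for all closed semipositive symplectic manifolds, all primes and all integral classes of degree two. We also construct Seidel's conjectural connection for iterates of a symplectomorphism and compute its $p$-curvature.

## 1. Introduction

Let $(M^{2n},\omega)$ be a compact connected symplectic manifold with convex contact type boundary, possibly empty. We assume that $M$ is *semipositive*: no $A\in\pi_2(M)$ has $\omega(A)>0$ and $3-n\le c_1(A)<0$. This includes the monotone case and the case $c_1=0$.

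Fix a commutative ring $R$. Let $\Lambda$ be the Novikov ring of series $\sum r_Aq^A$ with $r_A\in R$ and $A\in H_2(M;\mathbb Z)$. For $b\in H^2(M;\mathbb Z)$ put $\partial_bq^A=b(A)q^A$. The quantum connection is
$$D_b=u\,\partial_b+b\,*\,,\qquad |u|=2 .$$

### Previous results

For $c_1=0$ and one Novikov variable, Seidel [S1, Theorem 2.1] constructed a connection $\Gamma_q$ on $S^1$-equivariant Floer cohomology of slope $\epsilon$. It reduces to the quantum cap product under the forgetful map, and it agrees with the quantum connection for small $\epsilon$. He conjectured an analogue for $p$-th iterates of symplectomorphisms [S1, §5h]. Liebenschutz-Jones [LJ] constructed a multivariable version and proved that it is flat.

Etingof and Lee conjectured that modulo a prime $p$, the $p$-curvature $D_b^p-u^{p-1}D_b$ is the quantum Steenrod endomorphism $Q\Sigma_b$ of Seidel–Wilkins [SW]. The semipositive formulation is [R, Conjecture 1.25]. The following cases are known.

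- Lee [L] treated the torus-equivariant theory of $T^*(G/B)$, for almost all $p$.
- Pomerleano–Seidel [PS, Proposition 1.7] proved it for monotone $M$ and $b=c_1$. Earlier, Chen [C] had proved this up to a nilpotent error.
- Bai–Lee–Pomerleano [BLP] proved it for Calabi–Yau threefolds.
- Rezchikov [R] proved it for Calabi–Yau manifolds and large $p$, under assumptions on the Fukaya category.

Most recently, Seidel [S2] proved an analogue in an abstract TQFT framework, without applications to symplectic manifolds. That paper lists the version for fixed point Floer cohomology as conjectural.

### New results

Let $\Psi_b^N$ be the *equivariant $N$-fold cap product* on $HF^*_{\mathbb Z/N}(M,\epsilon)$. It counts cylinders that meet a Poincaré dual of $b$ at $N$ equally spaced points of a circle (§2). For $N=1$ it is the quantum cap product.

**Theorem 1.** For $G=S^1$ and $G=\mathbb Z/N$, there are canonical degree two endomorphisms $\nabla_b$ of $HF^*_G(M,\epsilon)$ with the following properties.

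(a) They are additive in $b$ and commute with each other. For $g\in\Lambda[[u]]$ one has $\nabla_b(gx)=g\nabla_bx+u(\partial_bg)x$.

(b) They commute with continuation maps and with restriction from $S^1$ to $\mathbb Z/N$. For every $\epsilon$, the PSS map intertwines $D_b$ with $\nabla_b$.

(c) For every $N\geq1$, on $HF^*_{\mathbb Z/N}(M,\epsilon)$,
$$\boxed{\ \nabla_b(\nabla_b-u)\cdots\big(\nabla_b-(N-1)u\big)=\Psi^N_b.\ }$$

In one Novikov variable, with $\Gamma_q=q^{-1}\nabla_b$, part (c) reads $\Gamma_q^N=q^{-N}\Psi_b^N$. The case $N=1$ is the commutative diagram of Seidel's theorem. The new assertion is (c) for $N\ge2$. For $G=S^1$, parts (a) and (b) are essentially due to [S1, LJ]. We reprove them because we define $\nabla_b$ differently.

**Theorem 2.** Let $M$ be closed and semipositive, let $p$ be any prime, and let $R=\mathbb F_p$. For every $b\in H^2(M;\mathbb Z)$,
$$Q\Sigma_b=D_b^p-u^{p-1}D_b\qquad\text{on }H^*(M;\Lambda)[[u,\theta]].$$
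Here $u$ and $\theta$ are the generators of $H^*(B\mathbb Z/p;\mathbb F_p)$, and $u$ is called $t$ in [SW].

There is no hypothesis on torsion in $H^*(M)$ or on the Fukaya category.

**Theorem 3.** Let $\phi$ be a symplectomorphism of a closed $M$. As in [S1, §5h], assume that its mapping torus has vanishing vertical first Chern class, and that the class of the fibrewise symplectic form has an integral lift $b$. Then for every $N$, the $R((q))$-module $HF^*_{\mathbb Z/N}(\phi^N)$ has an endomorphism $\Gamma_q$ satisfying
$$\Gamma_q(gx)=g\,\Gamma_qx+u(\partial_qg)x,\qquad \Gamma_q^N=q^{-N}\Psi_b^N .$$
Under the forgetful map, $\Gamma_q$ becomes the cap product with $q^{-1}b|_M$.

### Method

Givental proposed that the quantum connection is multiplication by an equivariant Chern class on a cover of the loop space [G, §6]. We realise the corresponding line bundle as an eigenline of covariant differentiation along the loop. Then $\nabla_b$ counts cylinders on which one Fourier coefficient of a section vanishes.

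The left side of (c) asks for $N$ consecutive Fourier coefficients to vanish. The right side asks for $N$ values to vanish. The discrete Fourier transform provides a homotopy between these conditions. The main work, Proposition 3.1, is to show that sphere bubbling does not obstruct this homotopy. A related identity in quasimap K-theory is due to Bai–Lee [BL].

## 2. The Floer-theoretic setting

This section fixes conventions and states the standard facts that we use. The references are [HS, FHS, PSS, MS], and [Hu, BO, S1] for families.

**Spheres.** Fix a generic compatible almost complex structure $J$. By semipositivity, every $J$-sphere has $c_1\ge0$. Simple spheres of Chern number $c$ with one marked point form a manifold $\mathcal S_c$ with an evaluation map to $M$, and
$$\dim\mathcal S_c=2n+2c-4. \tag{1}$$
We keep $J$ fixed and perturb only inhomogeneous terms. All data are standard near $\partial M$, so solutions do not reach $\partial M$ [S1, Lemma 4.1].

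**Bases.** Put $S^1=\mathbb R/\mathbb Z$. We use three principal circle bundles $P\to B$:

- the bundle over a point;
- $S^\infty\to\mathbb{CP}^\infty$;
- its pullback $P_N$ to $B_N=S^\infty/(\mathbb Z/N)$.

The bundle $P_N$ contains a canonical $\mathbb Z/N$-subbundle $\Sigma$, which meets each fibre in $N$ equally spaced points. Let $\lambda\to B$ be the line bundle of fibrewise functions with $\rho(w+t)=e^{2\pi it}\rho(w)$, and put $u=c_1(\lambda)$.

Choose a Morse–Smale flow on $B$ for which the finite projective or lens spaces, called *skeleta*, are unions of unstable manifolds. Every moduli space below lies over a skeleton, and generic choices are made one skeleton at a time. Choose a connection on $P$ that is flat near the critical points. On $P_N$, use the connection that makes $\Sigma$ horizontal.

For a flow line $v:\mathbb R\to B$, parallel transport identifies $v^*P$ with $\mathbb R\times S^1$, up to rotation. We consider maps $f:v^*P\to M$ satisfying
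$$\partial_sf+J\big(\partial_tf-X_{H_w}(f)\big)=Y_{s,w}(f). \tag{2}$$
Here $w=w(s,t)\in P$, the $H_w$ are Hamiltonians, and the $Y_{s,w}$ are vector fields that vanish for $|s|\gg0$. The input is at $s=+\infty$ and the output is at $s=-\infty$.

A *cap* of a loop $x$ is a 2-chain $C$ with $\partial C=-x$, modulo boundaries. The monomial $q^A$ acts by $C\mapsto C+A$. An input cap $C_+$ induces on each loop $f(s,\cdot)$ the cap
$$C_s=C_++f|_{[s,\infty)\times S^1}.$$

**Two models.** In the *Floer model*, $H$ is generic of slope $\epsilon$, where $\epsilon$ is not a Reeb period. A generator is a critical point of $B$ together with a capped nullhomologous orbit over it. We take the Novikov completion, and the product over the critical points of $B$. The differential counts solutions with $Y=0$ modulo translation. The three bases give $HF^*$, $HF^*_{S^1}$ and $HF^*_{\mathbb Z/N}$.

In the *Morse model*, $H=0$, so $f$ extends to a sphere. Its poles are required to lie on stable and unstable manifolds of a generic Morse function on $M$. The complex is the Morse complex of $B\times M$ with coefficients in $\Lambda$, and caps are classes in $H_2(M;\mathbb Z)$.

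PSS maps count cylinders with one end of each type. Continuation maps use $s$-dependent data. Restriction along $B'\to B$ counts cylinders that lie over a half flow line in $B'$ for $s\le0$, and over a matching half flow line in $B$ for $s\ge0$.

**Standard facts.** Operations count solutions $(v,f)$ of (2), not modulo translation, subject to constraints.

**(S1) Transversality.** For distinct points $z_i$ of the domain, the map $(v,f(z_1),\dots,f(z_m))$ is a submersion on the universal space of solutions $(v,f,Y)$. Hence any countable list of incidence problems is regular for generic $Y$.

**(S2) Compactness.** Over each skeleton, the energy is bounded in terms of $\omega(C_-)-\omega(C_+)$, where $C_-$ is the output cap. Counts therefore respect the Novikov completion.

A sequence with fixed input and output has a Gromov–Floer convergent subsequence. The limit has one *principal solution*, or two if a neck is stretched. Convergence to it is $C^\infty_{\rm loc}$ away from finitely many *bubble points*, where trees of spheres are attached.

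There may also be *outer parts*. These are trajectories of the differential, possibly with bubbles, and spheres at a Morse end or neck. The latter spheres are replaced by simple chains, as in [SW, §3]. Outer parts lower the expected dimension of the principal solutions by at least $2$. The only exception is a single rigid trajectory without bubbles, which lowers it by $1$.

**(S3) Gluing.** Suppose that the constraints are smooth functions of the restriction of $(v,f)$ to compact parts of the principal cylinders. Then each regular, rigid, once-broken configuration without spheres corresponds to exactly one end of the one-dimensional moduli space. A stretched Morse neck first becomes a node, and one then inserts a gradient segment whose length runs from $0$ to $\infty$ [PSS].

Our constraints are complex equations, so they are canonically cooriented and introduce no Koszul signs.

**Two operations.** Let $L\to M$ be a Hermitian line bundle with $c_1(L)=b$. Let $\sigma_\Omega$ be a transverse section, with zero set $\Omega$. Over $B_N$, the operation $\Psi_b^N$ counts solutions with
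$$f(1,w)\in\Omega\quad\text{for all } w\in\Sigma_{v(1)}. \tag{3}$$

Let $\rho$ be a generic section of $\lambda$, with zero set $V\subset B$. The operation $U$ counts solutions with $v(0)\in V$. It induces multiplication by $u$. For the comparison with the formal variable, see [S1, Lemma 3.8].

## 3. Fourier constraints

### Eigenlines

Choose a unitary connection on $L$ with curvature $-2\pi i\beta$. For a loop $x:P_y\to M$ with cap $C$, define its *frequency* by
$$a=\int_C\beta .$$
A prime will denote covariant differentiation in $t$. Let $\eta$ be a nowhere zero section of $x^*L$. By Stokes' theorem, a generic extension of $\eta$ over $C$ has
$$n(\eta)=a-\frac1{2\pi}\oint\operatorname{Im}(\eta'/\eta)\,dt \tag{4}$$
zeros, counted with signs. In particular, the holonomy around $x$ is $e^{-2\pi ia}$. So for $j\in\mathbb Z$,
$$\mathcal L_j=\{\xi\in\Gamma(x^*L):\ \xi'=2\pi i(a+j)\xi\}$$
is a complex line, and its elements have constant norm. The definition does not use an origin on $P_y$. Multiplication of sections gives $\mathcal L_j=\mathcal L_0\otimes\lambda_y^{\,j}$.

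Choose independent sections $\sigma_j$ of the pullback of $L$ to $P\times M$. Define $F_j\in\mathcal L_j$ to be the $L^2$-orthogonal projection of $w\mapsto\sigma_j(w,x(w))$. Explicitly, if $\xi\in\mathcal L_0$ has norm one, then
$$F_j=\varphi_j\,e^{2\pi ijt}\xi,\qquad \varphi_j=\oint\big\langle\sigma_j,\ e^{2\pi ijt}\xi\big\rangle\,dt. \tag{5}$$
We apply this to the capped loops $(f(s,\cdot),C_s)$.

### Three moduli problems

Let $I,\tilde I\subset\mathbb Z$ be finite sets.

**(A) One circle.** Require $F_j=0$ for all $j\in I$ on a circle $s=\ell$. The number $\ell$ is either fixed or a parameter.

**(B) Two circles.** Require $F_j=0$ for $j\in I$ on $s=-\ell$, and $\tilde F_j=0$ for $j\in\tilde I$ on $s=\ell$. The $\tilde F_j$ use independent sections, possibly of a different line bundle. Here $\ell$ is always a parameter, in $[0,\infty)$ or $\mathbb R$. The neck between the circles is stretched as $|\ell|\to\infty$.

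**(C) A circle with whiskers.** Let $I$ consist of $N$ consecutive integers, and let $w_1,\dots,w_N\in P_{v(0)}$ be distinct. The $k$-th *whisker* is the horizontal segment from the *root* $(0,w_k)$ to the *tip* $(1,w_k)$. Let $T_k$ be parallel transport in $f^*L$ along it. With $F_j$ computed on $s=0$, and with a parameter $\tau\in[0,1]$, require
$$\tau\,T_k\Big(\sum_{j\in I}F_j(w_k)\Big)+(1-\tau)\,\sigma_\Omega\big(f(1,w_k)\big)=0,\qquad k=1,\dots,N. \tag{6}$$

We use two versions of (C). In the first, $\{w_k\}=\Sigma_{v(0)}$; the system does not depend on the numbering of these points. In the second, $N=1$, and $w_1$ is a point over $v(0)$ of
$$Q=\{w\in P:\ \rho(w)\in[0,\infty)\}.$$
The manifold $Q$ is taken from [S1, §3a]. Its interior maps diffeomorphically onto $B\setminus V$, and its boundary is $P|_V$.

In all three problems we also allow paths of auxiliary data, and an additional condition $v(s)\in V$. Expected dimensions include all parameters.

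**Proposition 3.1.** For generic $Y$ and $\sigma_j$, these moduli spaces are regular. In expected dimension $d\le1$, no limit of solutions contains a sphere bubble. Consequently the spaces are finite for $d=0$, and are compactified by the once-broken configurations of (S3) for $d=1$.

*Proof.* The constraints do not extend continuously when a bubble meets a circle or a whisker. We show that they have limits once finitely many variables are added, and then we count dimensions. Let $(v_\nu,f_\nu)$ converge as in (S2), with principal solution $(v,f)$. We pass to subsequences freely.

*Step 1: limits on a circle.* We first show that the frequencies $a_\nu$ on a constraint circle are bounded. Choose $s_1$ to the right of the limiting circle, with no bubble point on $s=s_1$. The integrals of $f_\nu^*\beta$ over $s\ge s_1$ converge, by Gromov–Floer convergence. On the compact annulus in between, $|f_\nu^*\beta|\le\mathrm{const}\,|df_\nu|^2$, and the integral of the right side is bounded by the energy bound. So we may assume $a_\nu\to a$.

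Suppose that the limiting circle contains $r$ bubble points. Take $\xi_\nu\in\mathcal L_0$ of norm one. Away from the $r$ points, these sections solve linear ODEs with convergent coefficients. Hence they converge there, locally uniformly, to a section $\xi$ of $f^*L$ with
$$|\xi|=1,\qquad \xi'=2\pi ia\,\xi .$$

We regard the pair $(a,\xi)$, modulo an overall phase, as a new variable. For $r=0$ it ranges over a countable set. For $r\geq1$ it consists of the real number $a$ and one phase on each of the $r$ arcs, modulo one phase. In both cases it ranges over a manifold of **dimension $r$**.

The integrands in (5) are uniformly bounded. By dominated convergence, the numbers $\varphi_j$ converge to the same integrals formed with $f$ and $\xi$. In problems (A) and (B), the limit therefore satisfies $\varphi_j=0$. In (B) we introduce separate variables for the two circles, even when the circles coincide.

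*Step 2: limits on a whisker.* If the $k$-th tip is a bubble point, we discard the $k$-th equation of (6). Otherwise, the vectors $T_k\xi_\nu(w_k)$ converge to a unit vector $\eta_k\in L_{f(1,w_k)}$. If the closed whisker contains no bubble point, then $\eta_k=T_k\xi(w_k)$. If it contains one, we regard $\eta_k$ as **one new real variable**, on which the overall phase also acts. Writing $t_k$ for the coordinate of $w_k$, the limit equation is
$$\tau\Big(\sum_{j\in I}\varphi_je^{2\pi ijt_k}\Big)\eta_k+(1-\tau)\,\sigma_\Omega\big(f(1,w_k)\big)=0. \tag{7}$$

*Step 3: regularity of the limit spaces.* At each bubble point $z_i$, keep one simple sphere through $f(z_i)$ that underlies a component of the attached tree. The limit then defines a point of a *limit space*. Its points consist of the following data, subject to the limit equations of Steps 1 and 2:

- the parameters of the problem;
- the principal solutions, with the end conditions left by the outer parts;
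- distinct points $z_1,\dots,z_m$, each in a prescribed one of the positions in the table below;
- a simple sphere through each $f(z_i)$;
- the new variables.

We form separate limit spaces for the boundary faces of the parameter space, for $\ell=\pm\infty$, and for $\ell=0$ in (B). There are countably many limit spaces. The original moduli space is contained in one with $m=0$.

Before the limit equations are imposed, these spaces are manifolds of the expected dimension for generic $Y$, by (S1). This holds even if the chosen spheres coincide, because evaluation at the distinct points $z_i$ is a submersion onto $M^m$. The limit equations are smooth on these manifolds.

A constraint circle embeds into $P\times M$ by $w\mapsto(w,f(s,w))$. So a variation of $\sigma_j$ restricts to an arbitrary smooth section along it, and the numbers $\varphi_j$ can be varied arbitrarily and independently. By the Sard–Smale theorem, the equations $\varphi_j=0$ are regular for generic $\sigma_j$.

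The matrix $(e^{2\pi ijt_k})_{k,j}$ is invertible: up to rescaling its rows, it is a Vandermonde matrix with distinct nodes. So the same argument applies to any subsystem of (7) when $\tau>0$. On the face $\tau=0$, the equations (7) are incidence conditions at points other than the $z_i$, and (S1) applies.

*Step 4: dimensions.* A tree of total Chern number $c$ lowers the index of the principal solution by $2c$. The simple sphere that we keep has Chern number $c'$ with $0\le c'\le c$. By (1), requiring it to pass through $f(z_i)$ changes the dimension by $2c'-4$. So a bubble at a fixed point of the domain changes the dimension by at most $-4$. The other contributions, in real dimensions, are as follows.

| Position of $z_i$ | Freedom of $z_i$ | New variables | Discarded equations | Total change, at most |
|---|---|---|---|---|
| off the circles and whiskers | 2 | 0 | 0 | $-2$ |
| on one circle, not a root | 1 | 1 | 0 | $-2$ |
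| interior of a whisker | 1 | $\le1$ | 0 | $-2$ |
| a root | 0 | $\le2$ | 0 | $-2$ |
| a tip | 0 | 0 | 2 | $-2$ |
| on both circles of (B) | 1 | 2 | 0 | $-1$ |

The last row occurs only when $\ell=0$, which costs one further dimension. Hence every limit space with $m\ge1$ has dimension at most $d-2<0$, and is empty.

If $m=0$, then (S2) leaves only a single breaking without spheres, and only when $d=1$. For such limits the caps and the constraints converge in the ordinary sense, so (S3) applies. ∎

**Remark 3.2.** On a continuation cylinder, $J$ may follow a generic path in $s$. Semipositivity still excludes negative spheres, and $\mathcal S_c$ gains one dimension. On such cylinders we use only (A), with $\ell$ as a parameter.

For one bubble point, require its sphere to belong to the correct value of $s$. This condition is transverse, because the $s$-coordinate of the point is free. Omit the condition for the other bubble points. The first point then contributes at most $-2$, and each of the others at most $-1$. So the proposition still holds.

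## 4. Relations between the operations

This section applies to both the Floer and the Morse model. Let $E_I$ be the operation of degree $2|I|$ that counts rigid solutions of (A) with $\ell=0$. Write $E_j=E_{\{j\}}$, and write $\simeq$ for chain homotopy. Proposition 3.1 applies to every moduli space used below.

**Lemma 4.1.** $E_I$ is a chain map. Up to homotopy, it is independent of $Y$, of the $\sigma_j$ and of the connection on $L$. Up to homotopy, it commutes with $U$ and with continuation, restriction and PSS maps.

*Proof.* The ends of the one-dimensional spaces (A) give $dE_I=E_Id$. Generic paths of data give the independence.

Let $\Phi$ be one of the other maps. On the cylinder defining $\Phi$, impose (A) with a parameter $\ell\in\mathbb R$. As $\ell\to\pm\infty$, the circle splits off on a cylinder of its own, together with a copy of the data defining $E_I$. Caps are induced from the input, so they are compatible with this splitting. The two ends give $\Phi E_I$ and $E_I\Phi$. ∎

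**Definition.** $\nabla_b$ is the map induced by $E_0$ on cohomology.

**Lemma 4.2.** If $I$ and $\tilde I$ are disjoint, then $E_{I\cup\tilde I}\simeq E_IE_{\tilde I}$. The operations associated with any two line bundles commute up to homotopy.

*Proof.* Use (B) with the same bundle and connection on both circles, and with $\ell\in[0,\infty)$. At $\ell=0$ the equations are those defining $E_{I\cup\tilde I}$. The end $\ell=\infty$ gives $E_IE_{\tilde I}$.

For two line bundles, use (B) with $\ell\in\mathbb R$. The two ends give the two compositions. ∎

**Lemma 4.3.** Over $B_N$, if $I$ consists of $N$ consecutive integers, then $E_I\simeq\Psi_b^N$.

*Proof.* Use (C) with $\{w_k\}=\Sigma_{v(0)}$. Since $\Sigma$ is horizontal, (6) reduces to (3) at $\tau=0$.

At $\tau=1$, (6) says that $(F_j)_{j\in I}$ lies in the kernel of
$$\bigoplus_{j\in I}\mathcal L_j\longrightarrow\bigoplus_{k=1}^NL_{f(1,w_k)},\qquad(\xi_j)\longmapsto\Big(T_k\sum_j\xi_j(w_k)\Big)_k .$$
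This is a complex linear isomorphism, by the Vandermonde determinant. So the face $\tau=1$ is the moduli space defining $E_I$, with the same orientation. ∎

We next make $E_j$ explicit, using two further operations.

- $\iota$ counts solutions with $v(0)\notin V$ and $f(1,w_1)\in\Omega$, where $w_1$ is the point of $Q$ over $v(0)$.
- $W$ counts the same solutions as $U$, each weighted by the intersection number $C_1\cdot\Omega$.

For generic $Y$, the loops $f(1,\cdot)$ of the solutions counted by $U$ miss $\Omega$, so the weight is defined.

**Lemma 4.4.** $E_j\simeq\iota+W+jU$.

*Proof.* Use (C) with $I=\{j\}$ and $w_1\in Q$. The face $\tau=1$ gives $E_j$, and the face $\tau=0$ gives $\iota$. In a one-dimensional moduli space the corners are empty.

The remaining face is $w_1\in\partial Q$. It lies over the rigid solutions $(v,f)$ counted by $U$. Over each of them, we must count the zeros of (6) on the annulus of pairs $(w_1,\tau)\in P_{v(0)}\times[0,1]$.

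The space of unconstrained solutions is two-dimensional near $(v,f)$. On a punctured neighbourhood of $(v,f)$, identify $\mathcal L_j$ with $L_{f(1,w_1)}$ by $\xi\mapsto T_1\xi(w_1)$. Then (6) is a homotopy of sections of $\mathcal L_j$. The contribution of the annulus to $E_j-\iota$ is the winding number around the puncture at $\tau=0$, minus the winding number at $\tau=1$.

At $\tau=1$ the section is $F_j$. It extends over the puncture and is nonzero there, so its winding number is zero.

Now take $\tau=0$. A nonzero $\xi\in\mathcal L_j$ has $n(\xi)=-j$, by (4). Its horizontal transport $T\xi$ to $s=1$ also has $n(T\xi)=-j$, because transport creates no zeros. On the other hand, $n(\sigma_\Omega)=C_1\cdot\Omega$. So by (4), the ratio $\sigma_\Omega/T\xi$ has winding number $-(C_1\cdot\Omega+j)$ along the loop $f(1,\cdot)$.

When $v(0)$ circles $V$ once positively, the condition $\rho(w_1)>0$ makes $w_1$ run once negatively around the fibre. The contribution is therefore $C_1\cdot\Omega+j$ times the sign with which $(v,f)$ is counted in $U$. ∎

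## 5. The Morse model

**Proposition 5.1.** In the Morse model, $E_0$ induces $D_b=u\partial_b+b\,*$ on $H^*(B\times M;\Lambda)$.

*Proof.* The Morse differential preserves caps. So the component $E^{A_0,A}$ of $E_0$ from the cap $A_0$ to the cap $A_0+A$ is a chain map on the Morse complex of $B\times M$, and its homotopy class is independent of the data. We may compute each component with its own data. We may also work over a skeleton, since the cohomology of the skeleta stabilises in each degree.

*The case $A=0$.* Take $Y=0$. All solutions are constant and regular, and they cannot bubble because their energy is zero. So this choice is a valid endpoint for a path of data.

On constant loops with cap $A_0$, the frequency is $b(A_0)$, and $\mathcal L_0=L\otimes\lambda^{b(A_0)}$. Thus $F_0$ is a generic section of this bundle on $B\times M$. The operation counts flow lines through its zero set. Hence $E^{A_0,0}$ is the cup product with $b+b(A_0)u$.

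*The case $A\ne0$.* Consider the matrix entry between critical points $(c_+,x_+)$ and $(c_-,x_-)$ of $B\times M$. Put
$$k=|c_-|-|c_+|\ge0,\qquad\delta=|x_-|-|x_+|+2c_1(A).$$
Rigid solutions have $k+\delta=2$.

Suppose $k>0$, so that $\delta\le1$. We claim that there are no solutions when $Y$ is small. Otherwise, letting $Y\to0$ produces a connected nonconstant $J$-holomorphic nodal sphere of class $A$. It meets the closures of the stable and unstable manifolds prescribed by $x_\pm$.

If the two meeting points differ, they are joined by a simple chain of $l\ge1$ spheres of total Chern number at most $c_1(A)$. Such chains form a space of dimension at most $\delta-2l<0$. If the two points coincide, a simple sphere passes through the intersection of the two closures. By (1), such spheres form a space of dimension at most $\delta-4<0$. Both spaces are empty for generic $J$ and Morse function, which proves the claim.

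If $k=0$, then $v$ is constant. Choose the same small generic data over all critical points of $B$, and extend generically. Then $E^{A_0,A}$ is the identity on the Morse complex of $B$, tensored with the corresponding operation over a point.

Over a point, $V=\emptyset$, so Lemma 4.4 gives $E_0\simeq\iota$. The operation $\iota$ counts perturbed spheres with a third fixed marked point on $\Omega$. Its class $A$ part is therefore the class $A$ part $b\,*_A$ of the quantum product.

Summing over $A$ gives
$$\nabla_b(q^{A_0}x)=q^{A_0}\big(b(A_0)\,ux+b*x\big).\qquad\blacksquare$$

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Lemma 4.1 and Proposition 5.1 show that $\nabla_b$ is canonical and satisfies (b).

For (a), the operators commute by Lemma 4.2. The operations $\iota$ and $U$ are $\Lambda$-linear. Adding $A$ to the input cap adds $b(A)$ to $C_1\cdot\Omega$. So at chain level,
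$$(\iota+W)(gx)=g\,(\iota+W)x+(\partial_bg)\,Ux\qquad(g\in\Lambda). \tag{8}$$

By Lemma 4.1, $\nabla_b$ commutes with $u$. It also commutes with power series in $u$. Indeed, if $K$ is the homotopy for $U$, then $\sum_iU^iKU^{k-1-i}$ is a homotopy for $U^k$. It raises the Morse index in $B$ by at least $2k-2$, so these homotopies can be summed. Together with (8), this proves the Leibniz rule.

For additivity, apply Lemma 4.4 to $L\otimes\tilde L$ and the section $\sigma_\Omega\otimes\sigma_{\tilde\Omega}$, with $\Omega$ transverse to $\tilde\Omega$. This section fails to be transverse only on $\Omega\cap\tilde\Omega$. That set has codimension four, so it does not occur on the face $\tau=0$, by (S1) and the dimension count. Both $\iota$ and $W$ are additive under taking the union of $\Omega$ and $\tilde\Omega$.

For (c), Lemma 4.4 shows that $E_{-j}$ induces $\nabla_b-ju$. Lemmas 4.2 and 4.3 give
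$$E_0E_{-1}\cdots E_{-(N-1)}\ \simeq\ E_{\{0,-1,\dots,-(N-1)\}}\ \simeq\ \Psi_b^N.\qquad\blacksquare$$

**One Novikov variable.** Suppose that $b$ is an integral lift of $[\omega]$. Our constructions use a cap only through its frequency, so they apply unchanged over $R((q))$, with $q$ raising the frequency by one. Put $\Gamma_q=q^{-1}\nabla_b$. The relation $\nabla_bq^{-1}=q^{-1}(\nabla_b-u)$ gives
$$\Gamma_q^N=q^{-N}\prod_{j=0}^{N-1}(\nabla_b-ju). \tag{9}$$

For real periods, write Seidel's lift of $[\omega]$ as $\sum m_ib_i$ with integral classes $b_i$. By (8), the operator $q^{-1}\sum m_i(\iota_i+W_i)$ passes to his Novikov ring, and it has all the properties asserted in [S1, Theorem 2.1]. We do not need, and do not carry out, a chain-level comparison with the auxiliary choices made in [S1].

**Proof of Theorem 2.** Apply the proof of (c) in the Morse model, and use Proposition 5.1. For every $N$ and every $R$, we obtain
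$$\Psi_b^N=\prod_{j=0}^{N-1}(D_b-ju)\qquad\text{on }H^*(B_N\times M;\Lambda). \tag{10}$$
For $N=p$ and $R=\mathbb F_p$, the right side is $D_b^p-u^{p-1}D_b$. It remains to identify $\Psi^p_b$ with $Q\Sigma_b$.

We recall the definition from [SW]. One considers pairs $(w,f)$, where $w\in S^\infty$ and $f:\mathbb{CP}^1\to M$ solves $\bar\partial_Jf=\nu_w$. The inhomogeneous term is invariant under the simultaneous action of $\mathbb Z/p$ on $S^\infty$ and on $\mathbb{CP}^1$. Evaluation at the poles and at the $p$-th roots of unity maps the quotient space to
$$M\times\big(S^\infty\times_{\mathbb Z/p}M^p\big)\times M .$$
The operation $Q\Sigma_b$ inserts the input at one pole and the class $b^{\otimes p}\in H^{2p}_{\mathbb Z/p}(M^p;\mathbb F_p)$ in the middle factor. It reads off the output in $B_p\times M$ at the other pole.

A flow line $v$ is determined by $v(1)\in B_p$. So our space of pairs $(v,f)$ is this quotient space, for a particular generic $\nu$, and $\Sigma_{v(1)}$ is the set of roots of unity. The external power of the Thom class of $\Omega$ is the equivariant Thom class of $\Omega^p\subset M^p$. Hence inserting $b^{\otimes p}$ imposes exactly the condition (3), and $\Psi_b^p=Q\Sigma_b$.

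Under this identification $u=\pm t$, where $t$ is the generator used in [SW]. The sign records only conventions for the rotation and the poles, so it is independent of $M$ and $p$. To determine it, take $M=S^2$, $p=3$ and the point class $h$. Formula (10) gives
$$\Psi_h^3(1)=uq+qh-u^2h,$$
while [SW, Example 1.6] gives $Q\Sigma_h(1)=tq+qh-t^2h$. So $u=t$. ∎

**Corollary 6.1.** In the setting of Theorem 2, put $\psi_i=D_{b_i}^p-u^{p-1}D_{b_i}$. Suppose that $c=F(b_1,\dots,b_r)$ in mod $p$ quantum cohomology, for a polynomial $F$ over the Novikov ring. Then
$$Q\Sigma_c=F^{(p)}(\psi_1,\dots,\psi_r),$$
where $F^{(p)}$ is obtained by replacing each $q^A$ by $q^{pA}$. In particular, every quantum relation $F(b_1,\dots,b_r)=0$ gives a relation $F^{(p)}(\psi_1,\dots,\psi_r)=0$ among the $p$-curvatures.

*Proof.* By [SW, §§1–2], the map $c\mapsto Q\Sigma_c$ is multiplicative on even classes and satisfies $Q\Sigma_{q^Ac}=q^{pA}Q\Sigma_c$. It is additive after multiplication by $u$, and multiplication by $u$ is injective. Now apply Theorem 2. ∎

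## 7. Proof of Theorem 3

**The complex.** Let $M_\phi\to S^1$ be the mapping torus, with its closed fibrewise symplectic form $\omega_\phi$. Choose $L\to M_\phi$ with $c_1(L)=b$, and a connection with $\beta=\omega_\phi$. Define $\kappa:P_N\to S^1$ by
$$\kappa(\Sigma)=0,\qquad \kappa(w+t)=\kappa(w)+Nt .$$

Loops and cylinders are now maps to $M_\phi$ that cover $\kappa$. In (2), derivatives are taken with respect to the flat connection on $M_\phi$. Horizontal loops correspond to fixed points of $\phi^N$, so this is the Borel model of $HF^*_{\mathbb Z/N}(\phi^N)$.

In place of a cap, a loop carries a real number $a$ such that its holonomy is $e^{-2\pi ia}$. The variable $q$ raises $a$ by one. Along a cylinder we put
$$a_s=a_++\int_{[s,\infty)\times S^1}f^*\beta .$$
The difference $a_--a_+$ controls the energy. The lines $\mathcal L_j$ and the operations $E_I$ are defined as before. Choose $\Omega\subset M_\phi$ transverse to the fibre over $0$, and define $\Psi^N_b$ by (3).

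**Bubbling.** Choose a generic vertical almost complex structure that is also regular on the fibre over $0$. Simple spheres lie in fibres and have Chern number zero. With one marked point, they form a manifold of dimension $2n-3$, which maps to the $(2n+1)$-manifold $M_\phi$.

We use only whiskers rooted in $\Sigma$. A bubble point off the whiskers has a free $t$-coordinate, so evaluation at it is a submersion to $M_\phi$. A bubble point on a whisker lies in the fibre over $0$, where (1) applies. In both cases, meeting a sphere is a transverse condition of codimension four.

So the table in Proposition 3.1 is unchanged. Lemmas 4.1–4.3 follow with the same proofs, omitting PSS maps. Over a point, problem (C) with a single whisker identifies $E_0$ with the cap product by $b|_M$.

**The Leibniz rule.** We replace Lemma 4.4 by a direct argument. Define $E_{j+1}$ using the section $\sigma_{j+1}=\rho\,\sigma_j$. Then (5) gives $F_{j+1}=\rho F_j$.

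For generic data, the rigid moduli space is thus the disjoint union of the regular spaces that define $E_j$ and $U$. Each limit space is likewise a union of two regular spaces of the expected dimension. So this section is a valid endpoint for a generic path of data, and
$$E_{j+1}\simeq E_j+U .$$

If instead we use the same section for $E_0$ and $E_1$, then $q^{-1}E_0q=E_1$. Hence $E_0q-qE_0-qU=[d,K]$ for some $K$. Iterating gives homotopies
$$E_0q^m-q^mE_0\simeq mq^mU\qquad(m\in\mathbb Z).$$
Over each skeleton, these homotopies raise the $q$-adic valuation by at least $m$ minus a constant. They can therefore be summed over a Laurent series. Power series in $u$ are handled as in §6. This proves the Leibniz rule for $\Gamma_q=q^{-1}\nabla_b$.

Finally, $E_{-j}$ induces $\nabla_b-ju$. Lemmas 4.2 and 4.3, together with (9), give $\Gamma_q^N=q^{-N}\Psi_b^N$. ∎
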